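\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}[theorem]{`Main Theorem'}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\partial}
\newcommand{\dv}{\operatorname{div}}
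\newcommand{\im}{\operatorname{Im}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\hto}{\rightsquigarrow}

\begin{document}
\title{Generic Validity of the Nonlinear Fermi Golden Rule;\\
Asymptotic Stability of Nonlinear Schr\"odinger / Gross-Pitaevskii Ground States with Degenerate Neutral Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
A ground state of the nonlinear Schr\"odinger / Gross-Pitaevskii equation with neutral modes is known to be asymptotically stable if one assumes a nonlinear Fermi Golden Rule and several spectral conditions. We prove that in three dimensions all of these hypotheses hold for generic potentials. The nonlinearity is fixed, for instance cubic. The potential may be required to have any given symmetry, so that the neutral modes may be degenerate. The ground state need not be small, and the resonance with radiation may have any order. Consequently, for a residual set of potentials, ground states satisfying the classical criterion for orbital stability are asymptotically stable in $H^1$ outside a discrete set of frequencies, and all small ground states are asymptotically stable.

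\tableofcontents

\section{Introduction}
We consider the nonlinear Schr\"odinger / Gross-Pitaevskii (NLS/GP) equation
\begin{equation}\label{NLS}
i\D_t\psi=-\Delta\psi+V(x)\psi-f(|\psi|^2)\psi,\qquad x\in\R^3 .
\end{equation}
The main example is $f(\tau)=-g\tau$, $g\ne0$. A \emph{ground state} is a positive $H^1$ solution $\phi=\phi^\lambda$ of
\begin{equation}\label{GS}
-\Delta\phi+V\phi+\lambda\phi-f(\phi^2)\phi=0,\qquad\lambda>0 .
\end{equation}
It gives the standing wave $e^{i\lambda t}\phi^\lambda$.

\medskip\noindent\emph{Orbital stability:} Solutions starting near the circle $\{e^{i\gamma}\phi^\lambda\}$ stay near it if the energy is coercive at fixed mass \cite{We,GSS}. This is condition (Stab) below.

\medskip\noindent\emph{Asymptotic stability:} Whether these solutions converge to a ground state, up to radiation, is a harder question \cite{SW90}. The linearized flow usually has \emph{neutral modes}, localized oscillations with frequencies $0<E<\lambda$. They can decay only because their higher harmonics radiate \cite{Si,BP,SW99,TY}. The \emph{nonlinear Fermi Golden Rule} (FGR) is the hypothesis that the first harmonics able to radiate actually do so.

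Gang and Weinstein \cite{GW} treated one degenerate frequency with $2E>\lambda$, and showed that for localized data the neutral modes decay like $t^{-1/2}$. Gang \cite{Ga} allowed resonances among several such frequencies. Gang and Sigal \cite{GS} treated higher harmonics of a simple mode. The most general theorem is due to Cuccagna \cite{Cu}; see also \cite{CM3}. It covers $H^1$ data, any number of modes, any multiplicities and any order of resonance.

All of these theorems assume the FGR. They also assume, or work in a regime which guarantees, that the linearization has no threshold resonances or embedded eigenvalues. Verifying the FGR for generic systems is posed as an open question in \cite{GW}, and the survey \cite{CM2} records it as unproved outside very special situations. For small solutions there are partial results in which the Taylor coefficients of the \emph{nonlinearity} are varied \cite{BC,CM1}; they say nothing about a given nonlinearity such as the cubic one. The FGR has also been studied in particular one-dimensional models \cite{KKS,Ma,CM4}. As for embedded eigenvalues, their instability under perturbations of the matrix operator is studied in \cite{CPV}, and Kim \cite{Kim} has recently excluded them for pure powers with $V=0$.

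\medskip\noindent\textbf{Results of this paper -- removal of the FGR and spectral hypotheses:}
We fix the nonlinearity and a symmetry class of potentials, and prove that the hypotheses are generic within that class. Radial potentials and potentials with the symmetry of the cube, the examples of \cite{GW}, are two such classes.

\begin{mainthm}
For a generic potential with prescribed symmetry, every symmetric ground state satisfying {\rm(Stab)} is asymptotically stable in $H^1(\R^3)$, except possibly for a discrete set of frequencies on each branch. All sufficiently small ground states are asymptotically stable. The initial data need not be symmetric.
\end{mainthm}

Theorem \ref{main} is the precise statement, and includes decay rates. For the repulsive cubic equation (Stab) is automatic, so no hypothesis on the ground state remains. The proof rests on two observations.

\medskip\noindent\textbf{(1) Oscillating potentials act as new nonlinearities.}
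The FGR coefficient of order $K$ is a complicated sum of terms involving $K-2$ resolvents. It would be easy to make it nonzero if we could add to the equation a localized nonlinearity of degree $K$, but we may vary only $V$. Suppose that the coefficient vanishes for an open set of potentials. By analyticity it then vanishes for rapidly oscillating perturbations that are far from small in smooth norms, and hence for the homogenized equations. Iterating, we obtain localized nonlinearities of every degree. The ingredients are the homogenization of laminates \cite{MT} and the averaging familiar from Kapitza's pendulum. The iteration is modeled on the saturation method of control theory \cite{AS}.

\medskip\noindent\textbf{(2) Degenerate modes are detected at infinity.}
For a degenerate frequency, \emph{every} combination of modes must radiate. We show that generically all modes of one frequency decay in space at the same rate, with real analytic angular profiles. A product of such profiles cannot vanish identically. This makes the argument independent of the symmetry group.

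\medskip
That the FGR implies asymptotic stability in $H^1$ is, in substance, the theorem of \cite{Cu}. We include a proof, using the refined profiles of Cuccagna and Maeda \cite{CM1,CM3}, so that the condition we verify is exactly the condition we use. A time weight in this proof gives the decay rates. These extend to several degenerate modes the rate found in \cite{GS}; compare \cite{LLY} for Klein-Gordon equations.

\medskip\noindent\textbf{Outline of the paper:}
Sections \ref{s:not}--\ref{s:FGR} introduce the ground states, the linearized operator and the FGR. Section \ref{s:main} states the main theorem, and section \ref{s:ref} reduces it to three propositions. Observation (1) is made precise in section \ref{s:sat}. The three propositions are proved in sections \ref{s:gen}, \ref{s:freq} and \ref{s:dyn}. The appendix contains two lemmas on behavior at spatial infinity.

\section{Notation}\label{s:not}
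\begin{itemize}
\item[(1)] $r=|x|$, $\hat x=x/r$, $[K]=\{1,\dots,K\}$, $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.
\item[(2)] For scalar functions, $\langle u,u'\rangle=\operatorname{Re}\int u\overline{u'}$ and $\vec u=(u,\bar u)$. For $\C^2$-valued functions, $(U,U')=\int U\cdot\overline{U'}$. If $U=(u,v)$, then $n[U]=u+v$.
\item[(3)] $H^{1,s}=\langle x\rangle^{-s}H^1$, $X_\delta=e^{-\delta\langle x\rangle}W^{1,4}$, $Y_\delta=e^{-\delta\langle x\rangle}W^{-1,4}$. Since $4>3$, we have $X_\delta X_{\delta'}\subset X_{\delta+\delta'}$, and weak convergence in $W^{1,4}_{loc}$ implies locally uniform convergence. The number $\delta>0$ is small compared with all decay rates in question.
\item[(4)] An \emph{analytic set} is locally the common zero set of a family of holomorphic functions. We use Remmert's theorem \cite{GR}: the image of an analytic set under a proper holomorphic map is analytic.
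\end{itemize}

\section{Hamiltonian Structure and Lyapunov Stability of Solitons}
Equation \eqref{NLS} reads $i\D_t\psi=\cE'(\psi)$. It conserves
\[
\cE(\psi)=\frac12\int\Big(|\nabla\psi|^2+V|\psi|^2-\int_0^{|\psi|^2}f\Big)dx,\qquad \mathcal N(\psi)=\frac12\|\psi\|_2^2 .
\]
Fix $\nu>0$ and a closed subgroup $G\subset O(3)$, possibly trivial. ``Invariant'' means $G$-invariant.

\medskip\noindent\textbf{Assumptions on the nonlinearity and the potential:}
\begin{itemize}
\item[\textbf{(fA)}] $f$ is real analytic on $[0,\infty)$, $f(0)=0$ and $f'(0)\neq0$.
\item[\textbf{(fB)}] The map $\psi\mapsto f(|\psi|^2)\psi$ of $\C=\R^2$ has bounded third derivatives.
\item[\textbf{(VA)}] $V\in\cP$, the Fr\'echet space of real invariant functions with $e^{\nu\langle x\rangle}V$ in the Schwartz class.
\end{itemize}
The equation is then locally well-posed in $H^1$, with solutions locally in $L^2_tW^{1,6}$ \cite{Ca,KT}. Ground states are smooth and decay exponentially with all derivatives. Put
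\[
L_-=-\Delta+V+\lambda-f(\phi^2),\qquad L_+=L_--2f'(\phi^2)\phi^2 .
\]
As $\phi>0$, we have $L_-\ge0$ with kernel spanned by $\phi$. The stability criterion is:
\begin{itemize}
\item[\textbf{(Stab)}] $L_+$ is invertible, and $\langle L_+u,u\rangle\ge c\|u\|_{H^1}^2$ for $u\perp\phi$.
\end{itemize}
It holds if $L_+>0$. It also holds if $L_+$ is invertible with one negative eigenvalue and $\D_\lambda\|\phi^\lambda\|_2^2>0$. It implies $\langle\D_\lambda\phi,\phi\rangle=-\langle L_+^{-1}\phi,\phi\rangle\ne0$. By \cite{We,GSS}, it also implies that data at small $H^1$ distance $\eps$ from $\{e^{i\gamma}\phi\}$ give global solutions which stay within distance $C\eps$.

Let $\fM$ be the set of triples $(V,\lambda,\phi)$ with $V\in\cP$ and $\phi$ an invariant ground state satisfying (Stab). By the implicit function theorem in $X_\delta$, $\fM$ is locally a graph over $(V,\lambda)$, and $\phi$ is real analytic in $\lambda$. A \emph{branch} is a continuous curve $\{\phi^\lambda\}_{\lambda\in\cI}$ in $\fM$, with $V$ fixed and $\cI$ an open interval.

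Suppose $-\Delta+V$ has lowest eigenvalue $e_0<0$, with normalized eigenfunction $\phi_{lin}>0$. Put $c_0=f'(0)\|\phi_{lin}\|_4^4$. Bifurcation from a simple eigenvalue gives the analytic curve
\begin{equation}\label{bif}
\phi=\tau\phi_{lin}+O(\tau^3),\qquad\lambda=-e_0+c_0\tau^2+O(\tau^4).
\end{equation}
For small $\tau>0$ it lies in $\fM$, since the lowest eigenvalue of $L_+$ is $-2c_0\tau^2+O(\tau^4)$ and the rest of its spectrum stays away from zero. These are the \emph{small ground states}.

\section{The Linearized Operator about $\phi^\lambda$}
Let $(V,\lambda,\phi)\in\fM$. If $\psi=e^{i\lambda t}(\phi+u)$, the linearized equation is $i\D_t\vec u=\cH\vec u$, where
\[
\cH=\sigma_3\cL,\qquad \cL=L_--f'(\phi^2)\phi^2\begin{pmatrix}1&1\\1&1\end{pmatrix}=-\Delta+\lambda+\cV .
\]
The matrix $\cV$ is real, symmetric and exponentially decaying. For $\zeta=(u,v)$, the equation $\cL\zeta=\omega\sigma_3\zeta$ means
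\begin{equation}\label{pm}
L_+(u+v)=\omega(u-v),\qquad L_-(u-v)=\omega(u+v).
\end{equation}
If $\zeta$ is an eigenfunction and $\omega\ne0$, then $u+v\perp\phi$. So (Stab) gives $\omega(\sigma_3\zeta,\zeta)=(\cL\zeta,\zeta)>0$. Hence the spectrum of $\cH$ is real, and $(\sigma_3\cdot,\cdot)$ is positive definite on the eigenspace of each $\omega>0$. In particular nonzero eigenvalues are semisimple. The generalized kernel is spanned by $\sigma_3\vec\phi$ and $\D_\lambda\vec\phi$. The map $U\mapsto\sigma_1\bar U$ reverses the sign of $\omega$. The essential spectrum is $\{|\omega|\ge\lambda\}$.

\subsection{The spectrum of $\cH$}
For $\omega=\lambda+k^2$, let $R_0^\pm(\omega)$ be the diagonal convolution operator with kernels
\[
\frac{e^{\pm ikr}}{4\pi r},\qquad\frac{e^{-\sqrt{\lambda+\omega}\,r}}{4\pi r}.
\]
It inverts $-\Delta+\lambda-\omega\sigma_3$. We take $k\ge0$ for $\omega\ge\lambda$. For $0<\omega<\lambda$ we take $k\in i\R_+$ and use only $R_0^+$. As an operator $Y_\delta\to X_{-\delta}$ it is holomorphic in $k$ near these values. For $\omega<\lambda$ and small $\delta$ it maps $Y_\delta$ to $X_\delta$. Elements of $R_0^+Y_\delta$ are called \emph{outgoing}, and elements of $R_0^-Y_\delta$ \emph{incoming}.

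The operators $T^\pm(\omega)=I+R_0^\pm(\omega)\cV$ are compact perturbations of the identity on $X_{-\delta}$, and on $X_\delta$ if $\omega<\lambda$. We use two results of Agmon \cite{Ag}. First, $(-\Delta-\omega)^{-1}:H^{1,2}\to H^{1,-2}$ is norm continuous up to each side of the real axis and tends to zero as $|\omega|\to\infty$. So $T^\pm(\omega)$ is invertible for large $\omega$, locally uniformly on $\fM$. Second, if $k>0$ and $\hat F$ vanishes on $|\xi|=k$, then for $s\geq0$
\begin{equation}\label{agmon}
\|\langle x\rangle^s(-\Delta-k^2\mp i0)^{-1}F\|_2\le C_s\|\langle x\rangle^{s+1}F\|_2 ,
\end{equation}
locally uniformly in $k$.

Let $\omega>\lambda$, and let $U=R_0^+F$ solve $(\cL-\omega\sigma_3)U=N$. Since $F=N-\cV U$ and $\cV$ is real symmetric,
\begin{equation}\label{flux}
\im(U,N)=\im(R_0^+F,F)=c_k\int_{|\xi|=k}|\hat F_1|^2,\qquad c_k>0 .
\end{equation}
This vanishes exactly when $U$ is also incoming, and then $U$ decays rapidly by \eqref{agmon}. Thus $\ker T^+(\omega)$ is the $L^2$ eigenspace. The following condition therefore excludes embedded eigenvalues, as well as threshold eigenvalues and resonances.
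\begin{itemize}
\item[\textbf{(Spec)}] $T^+(\omega)$ is invertible for every $\omega\ge\lambda$.
\end{itemize}
Under (Spec) there are finitely many positive eigenvalues $E_1<\dots<E_m<\lambda$, possibly none, with eigenspaces $\cW_j$. Let $P_d$ be the Riesz projection onto the whole discrete spectrum. It satisfies $P_d^*\sigma_3=\sigma_3P_d$. We consider two further conditions.
\begin{itemize}
\item[\textbf{(Mult)}] The number $m$ and the dimensions of the $\cW_j$ are constant for nearby $\lambda$.
\item[\textbf{(NR)}] $\alpha\cdot E\notin\{0,\lambda\}$ for all $\alpha\in\mathbb Z^m$ with $0<|\alpha|\le2+2\lambda/E_1$.
\end{itemize}

\subsection{Behavior at spatial infinity}
The next two lemmas hold at every point of $\fM$. They are proved in the appendix.

\begin{lemma}\label{far}
Let $\omega>0$, and let $\zeta\ne0$ solve $\cL\zeta=\omega\sigma_3\zeta$.
\begin{itemize}
\item[(a)] $n[\zeta]$ does not have compact support.
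\item[(b)] Suppose $\zeta\in L^2$ and $\omega\ne\lambda$. Then there are $\kappa>0$, with $\kappa^2\in\{\lambda-\omega,\lambda+\omega\}$, and a real analytic function $A\not\equiv0$ on $S^2$ such that $re^{\kappa r}n[\zeta](r\hat x)\to A(\hat x)$ uniformly as $r\to\infty$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{sep}
Let $\omega>\lambda$ and $r_0>0$. Let $\Xi_y$ be continuous functions, with $y$ ranging over a compact set. Suppose that
$r^Ke^{\kappa r}\Xi_y(r\hat x)\to A_y(\hat x)$ uniformly in $(y,\hat x)$, where $A_y(\hat x)$ is jointly continuous and no $A_y$ vanishes identically. Then there are a complex radial $\beta\in C_c^\infty(\{r>r_0\})$ and finitely many bounded solutions $e^l$ of $\cL e=\omega\sigma_3e$ such that
\[
\text{for every }y\text{ there is an }l\text{ with }\int\beta\,\Xi_y\,n[e^l]\,dx\ne0 .
\]
Moreover $(\sigma_3e^l,\zeta)=0$ for every $L^2$ solution $\zeta$ of the same equation.
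\end{lemma}

\section{Fermi Golden Rule of Arbitrary Order}\label{s:FGR}
Assume (Spec) and (NR). Let $\omega_1,\dots,\omega_K\in\{E_1,\dots,E_m\}$, with repetitions allowed. For $I\subset[K]$ put $\omega_I=\sum_{l\in I}\omega_l$. The list is \emph{critical} if
\[
\omega_{[K]}>\lambda>\omega_I\quad\text{for every proper subset }I\subset[K].
\]
There are finitely many critical lists, and their lengths satisfy $2\le K\le K_*:=\lceil\lambda/E_1\rceil$.

Let $s_1,\dots,s_K$ be commuting variables with $s_l^2=0$. Put $s_I=\prod_{l\in I}s_l$, and define a linear map $\Lambda$ by $\Lambda s_I=\omega_Is_I$. For $U=(u,v)=\sum_{I\neq\emptyset}s_IU_I$ consider
\begin{equation}\label{formal}
\sigma_3\Lambda U=L_-U+\big[f(\phi^2)-f(\phi^2+\varrho)\big](\vec\phi+U),\qquad\varrho=\phi(u+v)+uv .
\end{equation}
Here $f(\phi^2+\varrho)$ stands for its Taylor expansion in $\varrho$, which terminates. This is \eqref{NLS} and its conjugate, expanded in the oscillations $s_l=e^{-i\omega_lt}$. The coefficient of $s_I$ is
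\begin{equation}\label{rec}
(\cL-\omega_I\sigma_3)U_I=-N_I .
\end{equation}
Each term of $N_I$ is a product of components of the $U_J$, where $J$ runs over a partition of $I$ into at least two blocks.

Take for $U_{\{l\}}$ an eigenfunction $\zeta_l$ with eigenvalue $\omega_l$. If $2\le|I|<K$, then $\omega_I$ is not in the spectrum, by (NR), so \eqref{rec} determines $U_I\in X_\delta$. For $I=[K]$ there is a unique outgoing solution $U^+$ and a unique incoming solution $U^-$. Both are multilinear in $(\zeta_1,\dots,\zeta_K)$.

\begin{itemize}
\item[\textbf{(FGR)}] $U^+\ne U^-$ for every critical list and all nonzero $\zeta_1,\dots,\zeta_K$.
\end{itemize}
By \eqref{flux}, this says that $-\im(U^+,N_{[K]})>0$. For $K=2$ this quantity is, up to normalization, the form $s^*\Gamma(z,\bar z)s$ of \cite{GW}, with $z$ and $s$ the amplitudes of $\zeta_1$ and $\zeta_2$. Thus (FGR) contains the matrix Fermi Golden Rule of that paper.

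\begin{definition}
A point of $\fM$ is \emph{regular} if (Spec), (Mult), (NR) and (FGR) hold.
\end{definition}

\section{Main Theorem}\label{s:main}
\begin{theorem}\label{main}
Assume {\rm(fA)} and {\rm(fB)}, and fix $\nu$ and $G$. There is a residual, hence dense, set $\cP_0\subset\cP$ such that the following holds for every $V\in\cP_0$.

On each branch $\{\phi^\lambda\}_{\lambda\in\cI}$, the frequencies which are not regular have no accumulation point in $\cI$. All sufficiently small ground states \eqref{bif} are regular.

If $\phi^{\lambda_0}$ is regular, there are $C,\eps_0>0$ such that for
$\eps:=\inf_\gamma\|\psi_0-e^{i\gamma}\phi^{\lambda_0}\|_{H^1}\le\eps_0$
the solution has the form
\[
\psi(t)=e^{i\gamma(t)}\big[\Phi(\lambda(t),z(t))+R(t)\big].
\]
Here $z$ is the vector of neutral mode amplitudes, and $\Phi(\lambda,z)=\phi^\lambda+O(|z|)$ is a polynomial in $z,\bar z$ with Schwartz coefficients. Moreover:
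\begin{itemize}
\item[(A)] $z(t)\to0$, $\lambda(t)\to\lambda_\infty$ with $|\lambda_\infty-\lambda_0|\le C\eps$, and $\|R\|_{L^2(\R_+;W^{1,6})}\le C\eps$. For some $\eta_+\in H^1$,
\[
\lim_{t\to\infty}\big\|\psi(t)-e^{i\gamma(t)}\phi^{\lambda_\infty}-e^{it\Delta}\eta_+\big\|_{H^1}=0 .
\]
\item[(B)] Suppose there are neutral modes. Let $\mu=1/(2K_*-2)$ if $K_*\ge3$, and fix any $\mu<1/2$ if $K_*=2$. If also $\psi_0\in W^{1,6/5}$, then, with $\eps_0$ depending on $\mu$,
\[
|z(t)|+\|R\|_{L^2(t,2t;W^{1,6})}\le C(\psi_0)\,t^{-\mu},\qquad t\ge1 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
For the repulsive cubic equation, $L_+=L_-+2g\phi^2>0$. The ground states are unique, hence invariant, and form one branch with $\cI=(0,-e_0)$. The theorem applies to this whole branch.
\end{remark}

\begin{remark}
In the three-dimensional setting of \cite{GW} one has $m=1$ and $K_*=2$. At regular frequencies the threshold and FGR hypotheses of that paper hold. So its conclusions, including the endpoint rate $t^{-1/2}$ which (B) misses, hold there without those hypotheses.
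\end{remark}

\section{Reformulation of the Main Theorem}\label{s:ref}
\begin{proposition}\label{P1}
The regular points contain an open dense subset of $\fM$.
\end{proposition}

\begin{proposition}\label{P2}
Fix $V\in\cP$. Parametrize a branch by $\lambda=\lambda_1\pm\tau$ with $\lambda_1\in\cI$, or parametrize the small ground states by \eqref{bif}. Then either all sufficiently small $\tau>0$ are regular, or no sufficiently small $\tau>0$ is regular.
\end{proposition}

\begin{proposition}\label{P3}
Conclusions {\rm(A)} and {\rm(B)} hold at every regular point.
\end{proposition}

These imply Theorem \ref{main}. Indeed, $\fM$ is separable and metrizable, so it is covered by countably many graphs over open sets $\mathcal O\times\cI'$. Take one of them and a subinterval $\cI''\subset\cI'$ with rational endpoints. By Proposition \ref{P1}, the $V\in\mathcal O$ having no regular frequency in $\cI''$ form a nowhere dense set. Let $\cP_0$ be the complement of the union of these countably many sets. For $V\in\cP_0$ the regular frequencies are dense on every branch, so the first alternative of Proposition \ref{P2} always holds.

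\section{The Effective Nonlinearity Generated by the Potential}\label{s:sat}
Fix $(V,\lambda,\phi)\in\fM$, an integer $K\ge1$ and a shell $\Omega=\{r_0<r<r_1\}$. We take $r_0$ so large that the series $f(\tau)=\sum f_l\tau^l$ has radius of convergence greater than $3\sup_{r>r_0}\phi^2$. The outer radius $r_1$ is arbitrary.

\subsection{An enlarged family of equations}
Let $\theta>0$ be invariant, with $\theta-1\in C_c^\infty(\Omega)$. Then $\phi_\theta=\theta^{1/2}\phi$ is a ground state, with the same $\lambda$, for the potential
\[
V_\theta=\Delta\phi_\theta/\phi_\theta-\lambda+f(\phi_\theta^2).
\]
We have $V_\theta-V\in C_c^\infty(\Omega)$. As $\theta\to1$ in $C_c^\infty(\Omega)$, the point $(V_\theta,\lambda,\phi_\theta)$ tends to $(V,\lambda,\phi)$ in $\fM$.

Write the unknown in \eqref{formal} for $\phi_\theta$ as $\theta^{1/2}U$. Put $w=(1,1)+U/\phi$, so that $\varrho=\phi^2(w_1w_2-1)$. The identity $L_-u=-\phi^{-1}\dv(\phi^2\nabla(u/\phi))$, applied to $\phi_\theta$, turns \eqref{formal} into
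\[
\theta\phi^2\sigma_3\Lambda w=-\dv(\theta\phi^2\nabla w)+\phi^2P_\theta(\varrho)w,\qquad
P_\theta(\varrho)=\theta\big[f(\theta\phi^2)-f(\theta\phi^2+\theta\varrho)\big].
\]
We embed these equations in the larger family
\begin{equation}\label{big}
(1+a_1)\phi^2\sigma_3\Lambda w=-\dv(\phi^2\mathsf A\nabla w)+\phi^2\big(P_1(\varrho)+Q(\varrho)\big)w,
\end{equation}
where
\[
\mathsf A=(1+a_1)(I-\hat x\hat x^T)+(1+a_2)^{-1}\hat x\hat x^T,\qquad Q=\sum_{j=1}^Kq_j\varrho^j,\qquad q_j=b_j+\D_rB_j .
\]
Here $a_1,a_2,b_j,B_j$ are bounded, complex, invariant functions vanishing outside $\Omega$. The distribution $q_j$ is given the norm $\inf(\|b_j\|_\infty+\|B_j\|_\infty)$, taken over its representations. Multiplication by $q_j$ is then bounded from $X_{-\delta}$ to $Y_\delta$.

The parameters $p=(a_1,a_2,Q)$ form a Banach space. We abbreviate $(0,0,Q)$ to $Q$. The equation for $V_\theta$ has parameter
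\[
p(\theta)=(\theta-1,\ \theta^{-1}-1,\ P_\theta-P_1),
\]
truncated at degree $K$. This expression is holomorphic in $\theta$ for $\|\theta-1\|_\infty<1$.

Write $p_n\hto p$ if the following holds: whenever $U^n$ solves \eqref{big} with parameter $p_n$ and frequencies $\omega_l^n\to\omega_l$, and $U^n\wto U$ in $W^{1,4}_{loc}$, the limit $U$ solves \eqref{big} with parameter $p$ and frequencies $\omega_l$. This covers the linearized equation, which is the case $U=s_1U_{\{1\}}$. Norm convergence implies $\hto$.

\begin{definition}
A subset $\cB$ of a small open ball $\mathbb B=\{\|p\|<\delta_0\}$ is \emph{admissible} if
\begin{itemize}
\item[(i)] its preimage under each holomorphic map from a domain in $\C^n$ to $\mathbb B$ is analytic;
\item[(ii)] $p_n\in\cB$, $p\in\mathbb B$ and $p_n\hto p$ imply $p\in\cB$.
\end{itemize}
\end{definition}
Finite unions of admissible sets are admissible.

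\subsection{Saturation}
Let $\cS_j$ be the space of polynomials $\sum_{l=1}^jb_l\varrho^l$ with complex invariant $b_l\in C_c^\infty(\Omega)$.

\begin{proposition}\label{sat}
Let $\cB$ be admissible. Suppose that for each real invariant $\vartheta\in C_c^\infty(\Omega)$ we have $p(1+t\vartheta)\in\cB$ for all small real $t$. Then $\cS_K\cap\mathbb B\subset\cB$.
\end{proposition}

\begin{proof}
We use one elementary fact. If $J_n$ and $\dv J_n$ are bounded in $L^4_{loc}$, and $h$ is a bounded periodic function of mean zero, then
\begin{equation}\label{osc}
h(nr)\,J_n\cdot\hat x\wto0 .
\end{equation}
To see this, test $\dv J_n$ against $n^{-1}H(nr)\varphi(x)$, where $H'=h$ and $\varphi$ is a test function.

\smallskip\noindent\emph{Step 1: rough $\theta$.}
By (i), applied to $t\mapsto p(1+t(\theta-1))$, there is $\delta_1>0$ such that $p(\theta)\in\cB$ for all smooth invariant $\theta$ as above with $\|\theta-1\|_\infty\le\delta_1$. A measurable invariant $\theta$ with this bound, equal to $1$ outside $\Omega$, is an almost everywhere limit of such functions $\theta_n$. The coefficients then converge in $L^q_{loc}$ for all finite $q$, so $p(\theta_n)\hto p(\theta)$. Hence $p(\theta)\in\cB$.

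\smallskip\noindent\emph{Step 2: laminates.}
Divide $\Omega$, up to a null set, into finitely many disjoint invariant open sets $O_l$. Let $\Theta_l$ be $1$-periodic step functions with $|\Theta_l-1|\le\delta_1$, and put $\theta_n=\Theta_l(nr)$ on $O_l$. We claim that
\begin{equation}\label{lam}
p(\theta_n)\hto\sum_l\mathbf 1_{O_l}\int_0^1p(\Theta_l(y))\,dy .
\end{equation}
Let $w^n\wto w$ be solutions. The flux $J_n=\theta_n\phi^2\nabla w^n$ and its divergence are bounded in $L^4_{loc}$. Pass to a subsequence with $J_n\wto J$, and work in one $O_l$.

Since $\phi^2\D_rw^n=\theta_n^{-1}J_n\cdot\hat x$, \eqref{osc} gives $\phi^2\D_rw=(\int_0^1\Theta_l^{-1})\,J\cdot\hat x$. The operator $x\times\nabla$ commutes with radial multipliers, and $w^n\to w$ locally uniformly. So $x\times J=(\int_0^1\Theta_l)\,\phi^2\,x\times\nabla w$. These two identities identify $J$ almost everywhere. In the terms without derivatives the coefficients are simply averaged. This proves \eqref{lam}.

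\smallskip\noindent\emph{Step 3: $\cS_1\cap\mathbb B\subset\cB$.}
The right sides of \eqref{lam} form a convex subset of $\cB$ containing $0$; for convexity, refine the partitions and concatenate the step functions. Given finitely many elements $p_l$ of this set, the preimage of $\cB$ under $t\mapsto\sum t_lp_l$ contains a real simplex. By (i) it is the whole convex domain of this map. By (ii), $\cS\cap\mathbb B\subset\cB$, where $\cS$ is the closed complex span of the right sides of \eqref{lam}.

Let $O\subset\Omega$ be invariant and open, with boundary of measure zero. The holomorphic function $s\mapsto\mathbf 1_Op(s)$, $0<|s|<2$, takes values in $\cS$ for real $s$ near $1$. By the Hahn-Banach and identity theorems it does so for all $s$, and its Laurent coefficients lie in $\cS$. Now
\[
P_s=-\sum_{l\ge1}f_l\,s^{l+1}\big[(\phi^2+\varrho)^l-\phi^{2l}\big].
\]
So the coefficient of $s^2$ in $\mathbf 1_Op(s)$ is $-f_1\mathbf 1_O\varrho$, and $f_1\ne0$ by (fA). A real invariant $b\in C_c^\infty(\Omega)$ is a uniform limit of linear combinations of such $\mathbf 1_O$, with $O$ among its superlevel sets in $\Omega$. Thus $\cS_1\subset\cS$.

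\smallskip\noindent\emph{Step 4: raising the degree.}
Assume $\cS_j\cap\mathbb B\subset\cB$, where $j<K$. For $Q,Q_\pm\in\cS_j$ put
\[
Q_n=Q+\D_r(e^{inr})Q_++\D_r(e^{-inr})Q_-\in\cS_j .
\]
Because $\D_r(e^{inr})b=\D_r(e^{inr}b)-e^{inr}\D_rb$, the norm of $Q_n$ is bounded, uniformly in $n$, by the $C^1$ norms of the coefficients of $Q$ and $Q_\pm$. We claim that
\begin{equation}\label{kap}
Q_n\hto Q-2\,\D_\varrho\big[(\phi^2+\varrho)Q_+Q_-\big].
\end{equation}
Let $w^n\wto w$ be solutions, and put $h_\pm(x,w)=\phi^2Q_\pm(\varrho)w$. The singular terms in \eqref{big} are
\begin{equation}\label{sing}
\D_r(e^{\pm inr})h_\pm=\dv(e^{\pm inr}h_\pm\hat x)-e^{\pm inr}\dv(h_\pm\hat x),\qquad h_\pm=h_\pm(x,w^n).
\end{equation}
Hence $J_n=\phi^2\nabla w^n-\sum_\pm e^{\pm inr}h_\pm\hat x$ and its divergence are bounded in $L^4_{loc}$. By \eqref{osc},
\[
e^{\pm inr}\phi^2\D_rw^n\wto h_\mp(x,w).
\]
By the chain rule, \eqref{sing} therefore converges in the sense of distributions to $-\phi^{-2}D_wh_\pm[h_\mp]$. Since $D_w\varrho[w]=2(\phi^2+\varrho)$, this limit equals
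\[
-\phi^2Q_\mp\big(Q_\pm+2(\phi^2+\varrho)\D_\varrho Q_\pm\big)w .
\]
Adding the two signs gives \eqref{kap}.

Now let $Q^*\in\cS_{j+1}$ have top coefficient $b$. Take a radial $\chi\in C_c^\infty(\Omega)$ equal to $1$ on the support of $b$, and choose
\[
Q_+=t\chi\varrho,\qquad Q_-=-\frac{t\,b\,\varrho^j}{2j+4},\qquad Q=t^2\Big(Q^*-b\varrho^{j+1}-\frac{j+1}{j+2}\,b\phi^2\varrho^j\Big).
\]
The limit in \eqref{kap} is then $t^2Q^*$. For small $t$ all $Q_n$ lie in $\cS_j\cap\mathbb B$, so $t^2Q^*\in\cB$ by (ii). By (i), $\C Q^*\cap\mathbb B\subset\cB$. This completes the induction.
\end{proof}

\section{Genericity; Proof of Proposition \ref{P1}}\label{s:gen}
We impose the conditions one at a time, each time passing to an open dense subset of $\fM$. To prove density we suppose that a condition fails on an open set, and take a base point $(V,\lambda,\phi)$ there. The failure for $V_\theta$ is expressed as $p(\theta)\in\cB$, with $\cB$ admissible. Proposition \ref{sat} then gives $tb\varrho^j\in\cB$ for small $t$, and a suitable $b$ leads to a contradiction. In each case $b$ depends only on the base point, and $r_1$ is chosen afterwards.

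\subsection{Admissibility}
After division by $\phi$, the coefficient of $s_I$ in \eqref{big} is
\[
\big(\cL-\omega_I\sigma_3+B(p,\omega_I)\big)U_I=-N_I(p).
\]
Here $B(p,\omega):X_{-\delta}\to Y_\delta$ is holomorphic, with norm $O(\|p\|)$. The source $N_I(p)\in Y_\delta$ is holomorphic in $p$ and in the $U_J\in X_\delta$. Put $T^\pm(p,\omega)=I+R_0^\pm(\omega)(\cV+B(p,\omega))$.

Compactly supported elements of $X_{-\delta}$ are both outgoing and incoming. So multiplication by $\theta^{1/2}$ identifies outgoing and incoming solutions for $p(\theta)$ with those for $V_\theta$.

Let $\cW=\ker T^+(\omega_0)$, and let $\ell$ be a bounded projection onto $\cW$. The Lyapunov-Schmidt reduction gives holomorphic linear maps $\Pi(p,\omega)$ on $\cW$, with $\ell\Pi=I$, and holomorphic square matrices $D(p,\omega)$, such that
\[
\ker T^+(p,\omega)=\Pi(p,\omega)\ker D(p,\omega)
\]
for $(p,\omega)$ near $(0,\omega_0)$. If $\omega_0=\lambda$ we keep $\omega=\lambda$ fixed. If $\omega_0<\lambda$ we work in $X_\delta$.

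Property (ii) will always follow from this remark.
\begin{itemize}
\item[\textbf{(C)}] Let $p_n\hto p$ in $\mathbb B$. Let $U^n$ be solutions with convergent frequencies, whose components have the form $R_0^\pm F^n$ with $F^n$ bounded in $Y_\delta$. Then a subsequence converges weakly to a solution for $p$ of the same form. Since $\ell$ has finite rank, a component $\Pi\zeta^n$ with $|\zeta^n|=1$ has a nonzero limit.
\end{itemize}

\subsection{Threshold resonances}
Invertibility of $T^+(\lambda)$ is an open condition. Suppose it fails on an open set. The set $\cB=\{p:\det D(p,\lambda)=0\}$ is admissible, by (C). By Lemma \ref{far}(a) and finite dimensionality, there is a radial $\beta\ge0$ in $C_c^\infty(\{r>r_0\})$ such that $\int\beta|n[\zeta]|^2>0$ for all nonzero $\zeta\in\cW$.

Proposition \ref{sat} gives $t\beta\phi^{-2}\varrho\in\cB$ for small $t$. So there are $U_t=\Pi\zeta_t$, $|\zeta_t|=1$, with
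\[
(\cL-\lambda\sigma_3)U_t=-t\beta\,n[U_t]\,(1,1).
\]
Along a sequence $t\to0$, $U_t\to\zeta\in\cW\setminus\{0\}$. Both $U_t$ and $\zeta$ lie in the range of the symmetric operator $R_0^+(\lambda)$. So pairing the left side with $\zeta$ gives zero. Dividing by $t$ and passing to the limit, we get $\int\beta|n[\zeta]|^2=0$, a contradiction.

\subsection{Embedded eigenvalues}
Work where $T^+(\lambda)$ is invertible. Condition (Spec) is open, by continuity and the bound at high energy. Suppose it fails on an open set. By the analytic Fredholm theorem the base point has finitely many embedded eigenvalues. Those of nearby points lie close to them.

For each such $\omega_0$, take a small closed disc around it in which $T^+(\omega)$ is invertible for $\omega\ne\omega_0$. Let $\cB_{\omega_0}$ be the set of $p$ for which some $\omega$ in the disc and some $\zeta\ne0$ satisfy
\[
D(p,\omega)\zeta=0,\qquad T^-(p,\omega)\Pi(p,\omega)\zeta=0 .
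\]
For small $p$ there are no solutions near the boundary of the disc, and $[\zeta]$ ranges over a projective space. So (i) follows from Remmert's theorem, and (ii) from (C). By \eqref{flux}, the union of the $\cB_{\omega_0}$ satisfies the hypothesis of Proposition \ref{sat}.

Apply Lemma \ref{sep} to $\Xi_\zeta=n[\zeta]$, with $\zeta$ in the unit sphere of $\cW$. Its hypothesis holds by Lemma \ref{far}(b) and linearity, since $\kappa=\sqrt{\lambda+\omega_0}$ is the only possibility. We obtain $\beta$ and $e^l$ for which the linear map
\begin{equation}\label{inj}
\cW\ni\zeta\mapsto\Big(\int\beta\,n[\zeta]\,n[e^l]\Big)_l
\end{equation}
is injective. We can take one \emph{real} $\beta$ for all the $\omega_0$. Indeed, consider linear combinations of the real and imaginary parts of the finitely many $\beta$ just found. For each $\omega_0$, some maximal minor of \eqref{inj} is a nonzero polynomial in the coefficients. Choose real coefficients at which none of these polynomials vanishes.

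By Proposition \ref{sat} there are an $\omega_0$, a real sequence $t\to0$, numbers $\omega_t\to\omega_0$, and functions $U_t\to\zeta\in\cW\setminus\{0\}$, both outgoing and incoming, with
\begin{equation}\label{emb}
(\cL-\omega_0\sigma_3)U_t=(\omega_t-\omega_0)\sigma_3U_t-t\beta\,n[U_t]\,(1,1).
\end{equation}
If $\omega_t$ were not real, one of $R_0^\pm(\omega_t)$ would have a decaying kernel, and $U_t$ would be an eigenfunction. This is impossible, because $L_++2t\beta$ is still positive on $\phi^\perp$. So $\omega_t$ is real. By \eqref{agmon} the $U_t$ decay uniformly, and $U_t\to\zeta$ in $L^1$.

Pairing \eqref{emb} with $\zeta$ gives $\omega_t-\omega_0=O(t)$. Integrating it against $e^l$ gives
\[
\int\beta\,n[U_t]\,n[e^l]=\frac{\omega_t-\omega_0}t\int\sigma_3U_t\cdot e^l\longrightarrow0,
\]
since $\int\sigma_3\zeta\cdot e^l=(\sigma_3e^l,\bar\zeta)=0$. This contradicts the injectivity of \eqref{inj}. Hence (Spec) holds on an open dense set.

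\subsection{Multiplicities and resonances among the neutral modes}\label{ss:mult}
Where (Spec) holds, the total multiplicity of the positive eigenvalues is locally constant. The number $m$ of distinct ones is lower semicontinuous and locally bounded. So $m$ and the $\dim\cW_j$ are locally constant on an open dense subset of $\fM$. From now on we work in that subset, where (Mult) holds.

Let $D_j,\Pi_j$ be the reduction at $E_j$. Since $E_j$ is semisimple, some entry of $D_j(0,\omega)$ has a simple zero at $E_j$. Let $E_j(p)$ be the holomorphic continuation of that zero. The set
\[
\cB_0=\{p:\ D_j(p,E_j(p))=0\ \text{for all }j\}
\]
consists of the $p$ for which no eigenvalue splits. It satisfies (i). If $p_n\in\cB_0$ and $p_n\hto p$, then (C), applied to a basis of each $\cW_j$, shows that $p\in\cB_0$ and $E_j(p_n)\to E_j(p)$. So $\cB_0$ is admissible, and Proposition \ref{sat} applies to it.

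For a radial $\beta\in C_c^\infty(\{r>r_0\})$, differentiate the eigenvalue equation along $p=t\beta\phi^{-2}\varrho$ at $t=0$. Pairing with the eigenfunction gives
\begin{equation}\label{dE}
\dot E_j\,(\sigma_3\zeta,\zeta)=\int\beta\,|n[\zeta]|^2\qquad\text{for every }\zeta\in\cW_j .
\end{equation}
As $\beta$ is arbitrary, the function
\[
\mu_j(r)=(\sigma_3\zeta,\zeta)^{-1}\int_{|x|=r}|n[\zeta]|^2\,dS,\qquad r>r_0,
\]
does not depend on $\zeta\in\cW_j\setminus\{0\}$. Hence all these $\zeta$ have the same exponent $\kappa_j$ in Lemma \ref{far}(b):
\begin{equation}\label{prof}
re^{\kappa_jr}n[\zeta](r\hat x)\to A_j[\zeta](\hat x),\qquad\mu_j(r)\sim c_je^{-2\kappa_jr},\quad c_j>0 .
\end{equation}
Here $A_j$ is an injective linear map from $\cW_j$ to real analytic functions on $S^2$. The $\kappa_j$ are distinct, because $\kappa_j^2=\lambda\pm E_j$.

Suppose that for some $\alpha\in\mathbb Z^m$ one of the relations $\alpha\cdot E=0$, $\alpha\cdot E=\lambda$ holds on an open set. Proposition \ref{sat} then applies to the admissible set $\{p\in\cB_0:\alpha\cdot E(p)=\alpha\cdot E\}$. By \eqref{dE}, $\sum\alpha_j\mu_j(r)=0$ for $r>r_0$. By \eqref{prof}, $\alpha=0$. Locally (NR) involves only finitely many $\alpha$, so it holds on an open dense set.

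\subsection{The Fermi Golden Rule}
On this last set the critical lists are locally constant. Fix one, say $\omega_l=E_{j_l}$, $l\in[K]$. By continuity and compactness of unit spheres, the set where (FGR) fails for this list is closed. Suppose it has an interior point, and take that as base point.

For small $p$ and $\zeta_l\in\cW_{j_l}$, put $\omega_l=E_{j_l}(p)$ and $U_{\{l\}}=\Pi_{j_l}(p,\omega_l)\zeta_l$. Solve for the remaining components by inverting $T^\pm(p,\omega_I)$. This gives $U^\pm(p;\zeta_1,\dots,\zeta_K)$, holomorphic in $p$ and multilinear in the $\zeta_l$. Let
\[
\cB=\{p\in\cB_0:\ U^+=U^-\ \text{for some nonzero }\zeta_1,\dots,\zeta_K\}.
\]
Property (i) follows from Remmert's theorem, as the $[\zeta_l]$ range over a product of projective spaces. Property (ii) follows from (C), because the weak limits are the unique solutions of the recursion for the limiting parameter. So Proposition \ref{sat} applies.

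Put $\Xi=\prod_ln[\zeta_l]$ with $|\zeta_l|=1$. By \eqref{prof},
\[
r^Ke^{\kappa r}\,\Xi\to\prod_lA_{j_l}[\zeta_l],\qquad\kappa=\sum_l\kappa_{j_l},
\]
uniformly. The limit is a product of nonzero real analytic functions on $S^2$, so it is not identically zero. Let $\beta$ and $e^l$ be given by Lemma \ref{sep} at the frequency $\omega_{[K]}$.

Take $p=t\beta\phi^{-K-1}\varrho^K/K!$. Since $K\ge2$ and $\varrho^K=K!\,\phi^K\Xi\,s_{[K]}$, this perturbation changes neither the linear operator nor the $U_I$ with $I\ne[K]$. Its only effect is to add $t\beta\Xi\,(1,1)$ to $N_{[K]}$. So $U^+-U^-$ is affine in $t$, and is defined for all $t\in\C$.

The set of $t\in\C$ for which $U^+-U^-$ vanishes at some unit vectors $\zeta_l$ is analytic, by Remmert's theorem. It contains all small $t$, so it is $\C$. Divide by $t$ and let $t\to\infty$. We find unit vectors $\zeta_l$ for which
\[
(\cL-\omega_{[K]}\sigma_3)U=\beta\Xi\,(1,1)
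\]
has a solution that is both outgoing and incoming. This solution decays rapidly, by \eqref{agmon}. Integrating against $e^l$ gives $\int\beta\,\Xi\,n[e^l]=0$ for every $l$, contrary to Lemma \ref{sep}. Proposition \ref{P1} is proved.\hfill$\square$

\section{Dependence on the Frequency; Proof of Proposition \ref{P2}}\label{s:freq}
In both cases $\lambda$ and $\phi$ extend holomorphically to complex $\tau$ near $0$. Assume that there are regular values $\tau>0$ arbitrarily close to $0$. We shall replace $\tau$ by a root $\tau^{1/n}$ when needed, without changing notation.

At $\tau=0$ and at small $\tau>0$, zero is an isolated eigenvalue of $\cH$ of algebraic multiplicity two. So the positive eigenvalues are bounded below by some $c>0$. Also $T^\pm(\omega)$ is invertible for $\omega\ge\lambda+k_0^2$, with $k_0$ fixed.

View $T^+$ as a holomorphic function of $(\tau,k)$, for $k$ near $[-k_0,k_0]\cup i[0,\sqrt{\lambda-c}\,]$. At $\tau=0$ it fails to be invertible at finitely many $k$. By Lyapunov-Schmidt reduction, Weierstrass preparation and Puiseux's theorem, the points of noninvertibility for small $\tau$ are finitely many holomorphic functions $k_j(\tau)$. Along each of them the reduced matrix has constant rank for $\tau\ne0$, and its kernel has a holomorphic basis by Cramer's rule.

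A real analytic function of $\tau$ is positive, negative or zero throughout a small interval $(0,\tau_0)$. Apply this to the real and imaginary parts of the $k_j$ and of their differences, and then to the finitely many functions that enter (NR). Conditions (Spec), (Mult) and (NR) hold for some arbitrarily small $\tau>0$, so they hold for all small $\tau>0$. The critical lists do not depend on $\tau$, and the $E_j(\tau)$ are holomorphic.

Fix a critical list. After taking a further root, all the $\sqrt{\omega_I-\lambda}$ are holomorphic in $\tau$. For $|I|\ge2$ the inverses of the corresponding operators $T^\pm(\omega_I)$ on $X_{-\delta}$ are meromorphic, by the analytic Fredholm theorem. We claim that all $U_I$ are meromorphic with values in $X_{-\delta}$, and all $N_I$ with values in $Y_\delta$. This needs an argument because $\omega_I$ may tend to $\lambda$.

Choose $\delta'$ with $2\delta'<\min(\nu,\sqrt{\lambda(0)/2})$, and let $(K+1)\delta<\delta'$. By induction on $|J|$, the $U_J$ with $\omega_J(0)\le\lambda(0)/2$ are meromorphic in $X_{\delta'}$. A term of $N_I$ with two blocks contains a factor $\phi$. In a term with three or more blocks, any two blocks have total frequency at most $\lambda(0)$ at $\tau=0$. So one block has frequency at most $\lambda(0)/2$. Thus every term has a factor in $X_{\delta'}$ and at most $K$ factors in $X_{-\delta}$. The claim follows by induction on $|I|$.

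Consequently $\tau^n(U^+-U^-)$ is holomorphic in $\tau$ for some $n$, and multilinear in the coordinates of the $\zeta_l$. By Remmert's theorem, the set of $\tau$ at which it vanishes for some nonzero $\zeta_l$ is an analytic subset of a disc. It omits the regular values, so it does not accumulate at $0$. Hence (FGR) holds for all small $\tau>0$.\hfill$\square$

\section{The Effective Equations and Decay; Proof of Proposition \ref{P3}}\label{s:dyn}
Let $\phi^{\lambda_0}$ be regular. Choose bases of the $\cW_j(\lambda)$ depending smoothly on $\lambda$. Let $z=(z_1,\dots,z_m)$ be the coordinates, and identify $z_j$ with the corresponding element of $\cW_j(\lambda)$.

A monomial has \emph{type} $(\alpha,\alpha')$ if it has degree $\alpha_j$ in $z_j$ and $\alpha_j'$ in $\bar z_j$. Call $\alpha\in\mathbb N^m$ \emph{critical} if the list containing each $E_j$ exactly $\alpha_j$ times is critical. Put
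\[
\omega_\alpha=\alpha\cdot E(\lambda_0),\qquad Z=\sum_{\alpha\ \rm critical}\ \prod_j|z_j|^{\alpha_j}.
\]
Then $|z|^{K_*}\lesssim Z\lesssim|z|^2$. Let $\mathcal J$ be the space of smooth functions of $(\lambda,z)$ of the form $\sum\mathfrak m(z)g_{\mathfrak m}(\lambda,z)$, with $g_{\mathfrak m}$ smooth, where $\mathfrak m$ runs over monomials of types $(\alpha,0)$ and $(0,\alpha)$ with $\alpha$ critical. Bounds on profiles hold in every Schwartz seminorm.

\subsection{The refined profile}
\begin{lemma}\label{profile}
There are a polynomial $\Phi(\lambda,z)=\phi^\lambda+O(|z|)$ and a vector field $\Upsilon(\lambda,z)$ in the variables $y=(\gamma,\lambda,z)$ with the following properties. Put $\Psi=e^{i\gamma}\Phi$ and $\cR=\cE'(\Psi)-iD\Psi\,\Upsilon$.
\begin{itemize}
\item[(a)] $\Upsilon_\gamma=\lambda+O(Z)$, $\Upsilon_\lambda=O(|z|^2)$, and $\Upsilon_j=-iE_jz_j+O(|z|^2|z_j|+Z)$.
\item[(b)] $\langle\cR,D\Psi\,h\rangle=0$ for every tangent vector $h$.
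\item[(c)] $e^{-i\gamma}\cR\in\mathcal J$. For critical $\alpha$, let $N_\alpha(z)$ be the part of type $(\alpha,0)$ of $\vec\cR$ at $\gamma=0$, $\lambda=\lambda_0$. Then $P_d\sigma_3N_\alpha=0$, and the outgoing solution of $(\cL-\omega_\alpha\sigma_3)U_\alpha=N_\alpha$ satisfies
\[
\im(U_\alpha,N_\alpha)\ge c\prod_j|z_j|^{2\alpha_j},\qquad c>0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Start from $\vec\Phi=\vec\phi^{\,\lambda}+\sum(z_j+\sigma_1\bar z_j)$, $\Upsilon_\gamma=\lambda$, $\Upsilon_\lambda=0$ and $\Upsilon_j=-iE_jz_j$. By induction on the degree we remove from $\vec\cR$ all terms of type $(\alpha,\alpha')$ with $\alpha\cdot E<\lambda$ and $\alpha'\cdot E<\lambda$. Adding terms of this type to $\vec\Phi$ and $\Upsilon$ changes $\vec\cR$ by
\[
\big(\cL-(\alpha-\alpha')\cdot E\,\sigma_3\big)\vec\Phi_{\alpha\alpha'}-i\sigma_3\Big[\Upsilon_\lambda\D_\lambda\vec\phi+\sum_j(\Upsilon_j+\sigma_1\overline{\Upsilon_j})\Big]_{\alpha\alpha'}
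\]
and by terms of higher degree. By (NR), the operator here is invertible unless $\alpha-\alpha'$ is zero or $\pm$ the $j$th unit vector. In those cases the solvability condition determines the new term of $\Upsilon_\lambda$ or $\Upsilon_j$, because $\langle\D_\lambda\phi,\phi\rangle\ne0$ and $(\sigma_3\cdot,\cdot)$ is definite on $\cW_j$. We take $\vec\Phi_{\alpha\alpha'}$ orthogonal to the kernel. This preserves smoothness in $\lambda$ and the symmetry $U=\sigma_1\bar U$.

Every remaining monomial is divisible by one of the $\mathfrak m$. So $e^{-i\gamma}\cR\in\mathcal J$, by Taylor's formula. The terms added to $\Upsilon$ all contain both $z$ and $\bar z$, and so do not enter the recursion for types $(\alpha,0)$. The substitution $z_j\mapsto z_j\sum_{\omega_l=E_j}s_l$ turns that recursion into \eqref{rec}. Hence the critical term of type $(\alpha,0)$ is $N_{[K]}/\alpha!$, evaluated at $\zeta_l=z_{j_l}$.

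The form $\langle iD\Psi\,\cdot,D\Psi\,\cdot\rangle$ is nondegenerate for small $z$. So (b) is achieved by adding to $\Upsilon$ a unique vector field with components in $\mathcal J$. Then (a) holds. The critical term changes by $\sigma_3d$ with $d\in\operatorname{Ran}P_d$, and the part of type $(\alpha,0)$ of (b) gives $P_d\sigma_3N_\alpha=0$. This change alters the outgoing and incoming solutions by the same function $(\cH-\omega_\alpha)^{-1}d$. So (FGR) and \eqref{flux} give $\im(U_\alpha,N_\alpha)>0$ whenever $\prod|z_j|^{\alpha_j}\ne0$. The lower bound follows by homogeneity and compactness.
\end{proof}

\subsection{The effective equations}
By orbital stability and the implicit function theorem we can write, for all $t\ge0$,
\[
\psi=\Psi(y)+\eta,\qquad\eta=e^{i\gamma}R,\qquad\langle i\eta,D\Psi\,h\rangle=0\ \text{ for all }h,
\]
with $y\in C^1$ and $|\lambda-\lambda_0|+|z|+\|R\|_{H^1}\lesssim\eps$. Then
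\begin{equation}\label{eta}
i\D_t\eta+iD\Psi(\dot y-\Upsilon)=\cE''(\Psi)\eta+\cR+\mathcal Q .
\end{equation}
By (fB),
\[
|\mathcal Q|\lesssim(|\Phi|+|R|)|R|^2,\qquad|\nabla\mathcal Q|\lesssim|\nabla\Phi||R|^2+(|\Phi|+|R|)|R||\nabla R| .
\]
H\"older's inequality gives $\|\mathcal Q\|_{W^{1,6/5}}\lesssim\eps\|R\|_{W^{1,6}}$.

Differentiating the definition of $\cR$ gives
$\cE''(\Psi)D\Psi h=D\cR\,h+iD^2\Psi(\Upsilon,h)+iD\Psi(D\Upsilon\,h)$.
Pair \eqref{eta} with $D\Psi h$. Using this identity, (b), and the orthogonality condition and its time derivative, we get
\begin{equation}\label{mod}
\langle iD\Psi(\dot y-\Upsilon),D\Psi h\rangle-\langle i\eta,D^2\Psi(\dot y-\Upsilon,h)\rangle=\langle\eta,D\cR\,h\rangle+\langle\mathcal Q,D\Psi h\rangle .
\end{equation}
Since $D\cR=O(|z|)$, it follows that $|\dot y-\Upsilon|\lesssim\eps\|R\|_6$. Together with (a), this gives
\begin{equation}\label{Ndot}
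\D_tN_\alpha(z)=-i\omega_\alpha N_\alpha(z)+O\big(\eps(Z+\|R\|_6)\big).
\end{equation}

Define $e(\cdot)$ by $e(\mathcal N(\phi^\lambda))=\cE(\phi^\lambda)$, so that $e'=-\lambda$. Put $\cA=\cE(\Psi)-e(\mathcal N(\Psi))$. The functional $\cE-e(\mathcal N)$ vanishes to second order at each $\phi^\lambda$, and its Hessian is positive on the neutral modes by (Stab). Hence $\cA$ is comparable to $|z|^2$.

Let $\tilde\Upsilon=\Upsilon+e'(\mathcal N(\Psi))\D_\gamma=O(\eps)$. By (b), $D\cA\,h=\langle iD\Psi\tilde\Upsilon,D\Psi h\rangle$. This vanishes for $h=\tilde\Upsilon$ by antisymmetry, and for $h=\D_\gamma$ by gauge invariance. So it vanishes for $h=\Upsilon$, and
\[
\dot\cA=-\langle iD\Psi(\dot y-\Upsilon),D\Psi\tilde\Upsilon\rangle=-\langle\eta,D\cR\,\tilde\Upsilon\rangle+O(\eps\|R\|_6^2),
\]
by \eqref{mod}. Computing $D\cR\,\tilde\Upsilon$ from (a) and (c), we obtain
\begin{equation}\label{Adot}
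\dot\cA=\sum_\alpha\omega_\alpha\im(\vec R,N_\alpha)+O\big(\eps(Z^2+\|R\|_6^2)\big).
\end{equation}

From now on $\cH$ and $P_d$ are taken at $\lambda_0$. The orthogonality condition gives $P_d\vec R=O(\eps\|R\|_6)$. Put $\cH_0=\sigma_3(-\Delta+\lambda_0)$ and $\tilde\cV=\cH-\cH_0-iP_d$. Then \eqref{eta} becomes
\begin{equation}\label{Req}
i\D_t\vec R=\big(\cH_0+\tilde\cV+\dot\vartheta\sigma_3\big)\vec R+\sigma_3\sum_\alpha(N_\alpha+\sigma_1\overline{N_\alpha})+\mathcal F,
\end{equation}
where $\dot\vartheta=\dot\gamma-\lambda_0=O(\eps)$ and $\|\mathcal F\|_{W^{1,6/5}}\lesssim\eps(Z+\|R\|_{W^{1,6}})$.

\subsection{Estimate for the radiation}
Fix $a\in[0,\frac12)$ and $T>0$, and put $\varpi(t)=(1+\eps t)^a$. Define
\begin{align*}
M&=\varpi(T)|z(T)|+\|\varpi Z\|_{L^2(0,T)}+\|\varpi R\|_{L^2(0,T;W^{1,6})},\\
\rho&=\eps+\|\varpi e^{it\Delta}R(0)\|_{L^2(\R_+;W^{1,6})} .
\end{align*}
The quantity $M$ is finite by the local theory. Constants below do not depend on $T$, and $o(1)$ refers to $\eps\to0$. Let
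\[
\cK_*F(t)=-i\int_0^t\frac{\varpi(t)}{\varpi(s)}\,e^{-i(t-s)\cH_0-i(\vartheta(t)-\vartheta(s))\sigma_3}F(s)\,ds,
\]
and let $\cK_0$ be the same operator with $\varpi=1$ and $\vartheta=0$.

The operator $\cK_*:L^2_tW^{1,6/5}\to L^2_tW^{1,6}$ is bounded uniformly in $\eps$. To see this, split time into the intervals $2^n\le1+\eps t<2^{n+1}$. For equal or adjacent intervals use the endpoint Strichartz estimate \cite{KT}. For intervals with indices $n'\le n-2$, the bound $\|e^{it\Delta}\|_{L^{6/5}\to L^6}\lesssim|t|^{-1}$ gives the summable norm $C2^{-(1/2-a)(n-n')}$.

Following Beceanu \cite{Be}, we compare $\cK_*$ with $\cK_0$ in local norms. From $H^{1,2}$ to $H^{1,-2}$, the kernel of the difference is bounded by
\[
C\langle t-s\rangle^{-3/2}\min\big(\eps|t-s|,(\eps|t-s|)^a\big).
\]
Hence $\|\cK_*-\cK_0\|_{L^2_tH^{1,2}\to L^2_tH^{1,-2}}\lesssim\eps^{1/2}$.

Under the transform $\int e^{i\omega t}\,\cdot\,dt$, the operator $I-\cK_0\tilde\cV$ has the symbol $I+(\cH_0-\omega)^{-1}\tilde\cV$. This is a compact perturbation of the identity on $H^{1,-2}$. It is holomorphic in $\im\omega>0$, continuous up to the real axis, and tends to $I$ at infinity.

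The symbol is injective for $\im\omega\ge0$. Indeed, an element $U$ of its kernel satisfies $(\cH-i-\omega)P_dU=0$, so $P_dU=0$. Then $U=0$: by (Spec) and the symmetry $U\mapsto\sigma_1\bar U$ if $\omega$ is in the essential spectrum, and by the definition of $P_d$ otherwise. By the Paley-Wiener theorem, $I-\cK_0\tilde\cV$ has a bounded causal inverse on $L^2(\R_+;H^{1,-2})$.

Let $\cK=(I-\cK_0\tilde\cV)^{-1}\cK_0$. Its symbol $-(\cH-iP_d-\omega-i0)^{-1}$ is bounded and continuous. Put $n_\alpha=\mathbf 1_{[0,T]}\varpi N_\alpha(z)$. Duhamel's formula for \eqref{Req} and the above bounds give
\begin{equation}\label{resp}
\varpi\vec R=\cK\sigma_3\sum_\alpha(n_\alpha+\sigma_1\overline{n_\alpha})+O(\rho+\eps^{1/2}M)\qquad\text{in }L^2(0,T;H^{1,-2}).
\end{equation}
Inserting this in Duhamel's formula once more,
\begin{equation}\label{str}
\|\varpi R\|_{L^2(0,T;W^{1,6})}\lesssim\rho+\|\varpi Z\|_{L^2(0,T)}+\eps^{1/2}M .
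\end{equation}

\subsection{Closing the estimates}
The function $n_\alpha$ takes values in a fixed finite dimensional space. By \eqref{Ndot} and $|\dot\varpi|\le\eps\varpi$, the distribution $(\D_t+i\omega_\alpha)n_\alpha$ is the sum of a function of $L^2$ norm $O(\eps M)$ and point masses at $0$ and $T$ of size $O(\eps^2+\eps M)$. Therefore
\[
\|\hat n_\alpha\|_{L^2(|\omega-\omega_\alpha|>\eps^{1/2})}\lesssim\eps+\eps^{1/2}M .
\]
The frequencies $\pm\omega_\alpha$ are distinct, by (NR). The symbol of $\cK$ at $\omega_\alpha$ sends $\sigma_3N_\alpha$ to $-U_\alpha$, because $P_d\sigma_3N_\alpha=0$. So \eqref{resp}, Plancherel's theorem and the continuity of the symbol give
\[
\int_0^T\varpi^2(\vec R,N_\alpha)\,dt=-\int_0^T\varpi^2(U_\alpha,N_\alpha)\,dt+O(\rho M)+o(1)M^2 .
\]
Multiply \eqref{Adot} by $\varpi^2$, integrate, and use Lemma \ref{profile}(c). We find
\[
\varpi(T)^2|z(T)|^2+\|\varpi Z\|_{L^2(0,T)}^2\lesssim\eps^2+\int_0^T(\varpi^2)'|z|^2\,dt+\rho M+o(1)M^2 .
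\]
Together with \eqref{str}, this gives for small $\eps$
\begin{equation}\label{close}
M^2\lesssim\rho^2+\int_0^T(\varpi^2)'|z|^2\,dt .
\end{equation}

\noindent\emph{Proof of (A).} Take $a=0$. Then $\rho\lesssim\eps$ by the Strichartz estimate, so $M\lesssim\eps$ for all $T$. Thus $|z|^{K_*}\in L^2(\R_+)$. Since $\dot z$ is bounded, $z(t)\to0$.

By \eqref{eta}, $(i\D_t+\Delta)\eta\in L^2(\R_+;W^{1,6/5})$. Hence $e^{-it\Delta}\eta(t)$ has a limit $\eta_+$ in $H^1$. In particular $\eta(t)\wto0$ and $\|\eta(t)\|_2$ converges. By conservation of mass, $\|\phi^{\lambda(t)}\|_2$ converges. As $\D_\lambda\|\phi^\lambda\|_2^2\ne0$, so does $\lambda(t)$.

\smallskip\noindent\emph{Proof of (B).} Take $a=\frac13$ if $K_*\ge3$, and $a=\mu\ge0$ if $K_*=2$. If $\psi_0\in W^{1,6/5}$, then $\|e^{it\Delta}R(0)\|_{W^{1,6}}=O(t^{-1})$, so $\rho<\infty$. By Young's inequality and $|z|^{K_*}\lesssim Z$, for each $c>0$
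\[
(\varpi^2)'|z|^2\le c\,\varpi^2Z^2+C_{c,\eps}(1+t)^{2a-K_*/(K_*-1)} .
\]
With $c$ small, \eqref{close} gives $M\le C(\psi_0)(1+T)^{a-\mu}$ in both cases. This is (B). The proofs of Proposition \ref{P3} and Theorem \ref{main} are complete.\hfill$\square$

\section{Summary and Discussion}
For a fixed analytic nonlinearity in three dimensions, and in every symmetry class of potentials, the Fermi Golden Rule of every order holds generically, together with the spectral hypotheses that accompany it. In this setting the question of generic validity raised in \cite{GW,CM2} has a positive answer.

The statement with no exceptions, for every potential and every frequency, is not proved here. The exceptional frequencies include those at which a neutral mode or one of its harmonics meets the threshold. We make no claim of stability or instability at those frequencies. For every potential, Proposition \ref{P2} shows that the regularity condition either fails on an interval of frequencies or fails only at isolated ones. We do not know whether the first alternative can occur for the cubic equation. A theorem for all potentials would have to exclude localized quasi-periodic solutions near the ground state without any genericity assumption.

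\section{Appendix}
\subsection{Decay of eigenfunctions: proof of Lemma \ref{far}}
Each component $w$ of $\zeta$ solves $(-\Delta+c)w=F$, where $c=\lambda\mp\omega$ and $F$ is the corresponding component of $-\cV\zeta$.

\smallskip\noindent\emph{Step 1: $\zeta$ cannot decay faster than every exponential.}
Suppose it does. We use a simple variant of the estimate of \cite{SU}. Write $x=(x_1,x')$, put $g=e^{tx_1}w$, and take the Fourier transform in $x'$. With $\varkappa^2=|\xi'|^2+c$ and $\operatorname{Re}\varkappa\ge0$,
\[
(\D_1-t-\varkappa)(\D_1-t+\varkappa)\hat g=-e^{tx_1}\hat F .
\]
On decaying functions, the first factor has an inverse whose kernel has $L^1$ norm at most $1/t$. The second has an inverse whose kernel is bounded by $1$. Since $\sup_{x'}|\cV|$ is integrable in $x_1$,
\[
\|e^{tx_1}\zeta\|_{L^\infty_{x_1}L^2_{x'}}\le\frac Ct\|e^{tx_1}\cV\zeta\|_{L^1_{x_1}L^2_{x'}}\le\frac Ct\|e^{tx_1}\zeta\|_{L^\infty_{x_1}L^2_{x'}} .
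\]
For large $t$ this forces $\zeta=0$. If $n[\zeta]$ has compact support, then so does $\zeta$, by \eqref{pm}. This proves (a).

\smallskip\noindent\emph{Step 2: a scalar alternative.}
Let $w\in L^2$, $c\ne0$ and $|F|\le Ce^{-br}$. We claim that either $w=O(e^{-b'r})$ for all $b'<b$, or else $0<c<b^2$ and $re^{\sqrt c\,r}w$ converges uniformly to a real analytic function $A\not\equiv0$.

The transform $\hat F$ is holomorphic in the tube $|\im\xi|<b$. If $c\ge b^2$, then $\xi\cdot\xi+c$ has no zeros in the tube. Otherwise its zero set there is
\[
\Sigma=\{\xi'+i\xi'':\ \xi'\perp\xi'',\ |\xi''|^2-|\xi'|^2=c,\ |\xi''|<b\}.
\]
This is a disc bundle over the totally real sphere $\sqrt{-c}\,S^2$. So it is a connected complex surface, and $\hat F$ vanishes on $\Sigma$ as soon as it vanishes on that sphere.

If $c<0$, then $\hat F$ vanishes on the sphere, because $\hat w\in L^2$. If $0<c<b^2$, Green's function gives
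\[
re^{\sqrt c\,r}w(r\hat x)\to A(\hat x)=\frac1{4\pi}\int e^{\sqrt c\,\hat x\cdot y}F(y)\,dy .
\]
This $A$ is real analytic, and is a multiple of the restriction of $\hat F$ to the sphere. Thus, unless the second alternative holds, $\hat w=\hat F/(\xi\cdot\xi+c)$ is holomorphic in the tube. The first alternative then follows from the Paley-Wiener theorem and local elliptic estimates.

\smallskip\noindent\emph{Step 3.}
Let $b_*$ be the supremum of the $b\ge0$ with $\zeta=O(e^{-br})$. It is finite by Step 1. Since $\cV$ decays exponentially, Step 2 applies to both components with some $b>b_*$. At least one component must satisfy the second alternative. The two values of $c$ are different, so one component dominates the other at infinity. This proves (b).\hfill$\square$

\subsection{Generalized eigenfunctions: proof of Lemma \ref{sep}}
Let $k^2=\omega-\lambda$ and $h\in C^\infty(S^2)$. Put
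\[
e_0=\Big(\frac k{2\pi i}\int_{S^2}e^{-ik\hat\xi\cdot x}h(\hat\xi)\,d\hat\xi,\ 0\Big).
\]
By the Fredholm alternative, $T^+(\omega)e=e_0$ is solvable if $\int\cV\zeta\cdot e_0=0$ for all $\zeta\in\ker T^+(\omega)$. This holds on integrating by parts, since $\cV\zeta=-(-\Delta+\lambda-\omega\sigma_3)\zeta$ and $\zeta$ decays rapidly.

The solution $e$ is bounded and satisfies $\cL e=\omega\sigma_3e$. As $(\sigma_3\cdot,\cdot)$ is definite on the eigenspace, we may subtract an eigenfunction so that $(\sigma_3e,\zeta)=0$ for all such $\zeta$. By stationary phase,
\[
n[e](r\hat x)=r^{-1}\big(e^{-ikr}h(\hat x)+e^{ikr}\tilde h(\hat x)+o(1)\big)
\]
for some continuous $\tilde h$.

By compactness there are finitely many $h_l$, and $c>0$, such that $\max_l|\int_{S^2}A_yh_l|\ge c$ for all $y$. Let $e^l$ be the corresponding solutions. Choose $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$ and $\int\chi(s)e^{2iks}ds=0$, and put
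\[
\beta=r^{K-1}e^{\kappa r}e^{ikr}\chi(r-r_*).
\]
As $r_*\to\infty$, $\int\beta\,\Xi_y\,n[e^l]\,dx\to\int_{S^2}A_yh_l$, uniformly in $y$. Any large $r_*$ therefore has the required property.\hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa 2 (1975).
\bibitem{AS} A. Agrachev, A. Sarychev, Navier-Stokes equations: controllability by means of low modes forcing, J. Math. Fluid Mech. 7 (2005).
\bibitem{BC} D. Bambusi, S. Cuccagna, On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential, Amer. J. Math. 133 (2011).
\bibitem{Be} M. Beceanu, New estimates for a time-dependent Schr\"odinger equation, Duke Math. J. 159 (2011).
\bibitem{BP} V. Buslaev, G. Perelman, On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. 164 (1995).
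\bibitem{Ca} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, 2003.
\bibitem{Cu} S. Cuccagna, The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states, Comm. Math. Phys. 305 (2011).
\bibitem{CM1} S. Cuccagna, M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, Ann. PDE 7 (2021).
\bibitem{CM2} S. Cuccagna, M. Maeda, A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II, Discrete Contin. Dyn. Syst. Ser. S 14 (2021).
\bibitem{CM3} S. Cuccagna, M. Maeda, Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method, J. Evol. Equ. 22 (2022).
\bibitem{CM4} S. Cuccagna, M. Maeda, On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule, arXiv:2405.11763.
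\bibitem{CPV} S. Cuccagna, D. Pelinovsky, V. Vougalter, Spectra of positive and negative energies in the linearized NLS problem, Comm. Pure Appl. Math. 58 (2005).
\bibitem{Ga} Z. Gang, A resonance problem in relaxation of ground states of nonlinear Schr\"odinger equations, arXiv:1505.01107.
\bibitem{GS} Z. Gang, I. M. Sigal, Relaxation of solitons in nonlinear Schr\"odinger equations with potential, Adv. Math. 216 (2007).
\bibitem{GW} Z. Gang, M. I. Weinstein, Dynamics of nonlinear Schr\"odinger/Gross-Pitaevskii equations: mass transfer in systems with solitons and degenerate neutral modes, Anal. PDE 1 (2008).
\bibitem{GR} H. Grauert, R. Remmert, Coherent Analytic Sheaves, Springer, 1984.
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
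\bibitem{Kim} T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.
\bibitem{KKS} A. Komech, E. Kopylova, D. Stuart, On asymptotic stability of solitary waves for Schr\"odinger equation coupled to nonlinear oscillator, II, arXiv:0807.1878.
\bibitem{LLY} Z. Lei, J. Liu, Z. Yang, Energy transfer, weak resonance, and Fermi's golden rule in Hamiltonian nonlinear Klein-Gordon equations, arXiv:2201.06490, and its sequel on the general case.
\bibitem{Ma} Y. Martel, Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation, Invent. Math. 237 (2024).
\bibitem{MT} F. Murat, L. Tartar, H-convergence, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997.
\bibitem{Si} I. M. Sigal, Non-linear wave and Schr\"odinger equations I, Comm. Math. Phys. 153 (1993).
\bibitem{SW90} A. Soffer, M. I. Weinstein, Multichannel nonlinear scattering for nonintegrable equations, Comm. Math. Phys. 133 (1990).
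\bibitem{SW99} A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).
\bibitem{SU} J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987).
\bibitem{TY} T.-P. Tsai, H.-T. Yau, Asymptotic dynamics of nonlinear Schr\"odinger equations: resonance-dominated and dispersion-dominated solutions, Comm. Pure Appl. Math. 55 (2002).
\bibitem{We} M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}
\end{document}
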